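# Complete convergence for voter models with heterozygosity selection throughout the coexistence phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the neutral Neuhauser–Pacala, affine and rebellious voter models together with their parity preserving duals. In every dimension and for every competition parameter $\alpha<1$, we prove that survival and coexistence are equivalent, and that either implies complete convergence for both the model and its dual. The set of parameters for which this happens is open. The proof obtains a block construction from survival alone, without monotonicity or correlation inequalities.

## 1. Introduction and main results

**1.1. The models.** Sturm and Swart [16] studied three spin systems $X=(X_t)_{t\ge0}$ on $\{0,1\}^{\mathbb Z^d}$ in which a locally rare type has an advantage. Each has a *competition parameter* $\alpha$ and becomes an ordinary voter model at $\alpha=1$. We assume throughout that $0\le\alpha<1$.

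**Definition 1** (Three voter models). Let $d,R\ge1$ with $(d,R)\ne(1,1)$. Put $\mathcal N_i:=\{j:0<\|j-i\|_\infty\le R\}$, and let $\phi$ be the fraction of sites in $\mathcal N_i$ whose type differs from $x(i)$. The spin $x(i)$ flips at rate $\phi(1-\phi+\alpha\phi)$ in the *neutral Neuhauser–Pacala model* [15], and at rate $\alpha\phi+(1-\alpha)1_{\{\phi>0\}}$ in the *affine voter model*. In the *rebellious voter model*, $d=1$ and the rate is
$$\alpha\big(1_{\{x(i-1)\ne x(i)\}}+1_{\{x(i)\ne x(i+1)\}}\big)+(1-\alpha)\big(1_{\{x(i-2)\ne x(i-1)\}}+1_{\{x(i+1)\ne x(i+2)\}}\big).$$

**1.2. Duality.** We regard configurations as vectors over the field with two elements. We write $\delta_i$ for the indicator of $\{i\}$, $|x|$ for the number of ones in $x$, and $\underline0,\underline1$ for the constant configurations. If $x$ or $y$ is finite, we set $\langle y,x\rangle:=\sum_iy(i)x(i)$ mod 2.

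A *cancellative system* jumps from $x$ to $(1+A)x$ at rate $a(A)$, where $A$ runs over the matrices with finitely many nonzero entries [11]. By [16, Section 1.2], our models are of this form, with the following matrices.

- *Neuhauser–Pacala:* $\delta_i(\delta_i+\delta_j)^{\mathrm T}$ at rate $\alpha/|\mathcal N_i|$ for $j\in\mathcal N_i$, and $\delta_i(\delta_j+\delta_k)^{\mathrm T}$ at rate $(1-\alpha)/|\mathcal N_i|^2$ for pairs $\{j,k\}\subset\mathcal N_i$.
- *Affine:* the same first family, and in addition $\delta_i1_\Delta^{\mathrm T}$ at rate $(1-\alpha)2^{1-|\mathcal N_i|}$ for even sets $\Delta\subset\mathcal N_i\cup\{i\}$.
- *Rebellious:* $\delta_i(\delta_i+\delta_{i\pm1})^{\mathrm T}$ at rate $\alpha$, and $\delta_i(\delta_{i\pm1}+\delta_{i\pm2})^{\mathrm T}$ at rate $1-\alpha$.

The *dual* $Y$ uses the transposed matrices. It is a system of branching annihilating random walks that preserves the parity of $|Y_t|$. With superscripts denoting initial states,
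$$\mathbb E\big[(-1)^{\langle y,X^x_t\rangle}\big]=\mathbb E\big[(-1)^{\langle Y^y_t,x\rangle}\big]\qquad(x\text{ or }y\text{ finite}).\tag{1.1}$$

Let $\rho_q(x)$ be the probability that $X^x$ ever hits $\underline q$, and let $\rho(y)$ be the probability that $Y^y$ ever hits $\underline0$. From product measure with intensity $1/2$, the laws of $X_t$ and $Y_t$ converge to translation invariant laws $\nu_X^{1/2}$ and $\nu_Y^{1/2}$. These are invariant for the dynamics, and by (1.1) they are characterized by
$$\int(-1)^{\langle y,x\rangle}\nu^{1/2}_X(dx)=\rho(y)\quad(|y|<\infty),\qquad\int(-1)^{\langle y,x\rangle}\nu_Y^{1/2}(dy)=\rho_0(x)\quad(|x|<\infty).\tag{1.2}$$

**Definition 2** (Long-time behavior). The process $X$ *survives* if $\rho_0(x)<1$ for some finite $x$. It *coexists* if it has an invariant law that gives no mass to $\{\underline0,\underline1\}$. The process $Y$ *survives* if $\rho(y)<1$ for some finite $y$ with $|y|$ even. It *persists* if it has an invariant law that gives no mass to $\underline0$. It is *stable* if the one-particle state is positively recurrent for $Y$ modulo translations.

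By [16, Lemma 1],
$$\begin{aligned}X\text{ coexists}&\iff\nu_X^{1/2}(\{\underline0,\underline1\})<1\iff Y\text{ survives},\\ Y\text{ persists}&\iff\nu_Y^{1/2}(\{\underline0\})<1\iff X\text{ survives}.\end{aligned}\tag{1.3}$$

**1.3. Results.** Theorem 3 of [16] identifies the translation invariant equilibria of $X$ and $Y$. It gives convergence from translation invariant initial laws under extra assumptions: for $X$, that $\alpha>0$ and $Y$ is not stable; for $Y$, that $\alpha>0$ and $d\ge2$. Theorem 4 of [16] gives convergence from all initial laws, known as *complete convergence*, for the rebellious voter model with small $\alpha$.

Complete convergence is also known for the affine model with $\alpha=0$, by Handjani [12]. Cox and Perkins [7, 8] proved it for the Neuhauser–Pacala and affine models with $d\ge2$ and $\alpha$ close to one. These results all concern the ends of the parameter interval. Our main theorem covers the whole interval.

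**Theorem 1** (Complete convergence). *Let $X$ be any of the three models, with $0\le\alpha<1$, and let $Y$ be its dual.*

(a) *The following are equivalent: $X$ survives; $X$ coexists; $Y$ survives; $Y$ persists.*

(b) *If these conditions hold, then $\nu_X^{1/2}(\{\underline0,\underline1\})=0=\nu_Y^{1/2}(\{\underline0\})$, and for all $x,y\in\{0,1\}^{\mathbb Z^d}$, as $t\to\infty$,*
$$\begin{aligned}\mathbb P[X^x_t\in\cdot\,]&\Longrightarrow\rho_0(x)\delta_{\underline0}+\rho_1(x)\delta_{\underline1}+\big(1-\rho_0(x)-\rho_1(x)\big)\nu_X^{1/2},\\ \mathbb P[Y^y_t\in\cdot\,]&\Longrightarrow\rho(y)\delta_{\underline0}+\big(1-\rho(y)\big)\nu_Y^{1/2}.\end{aligned}\tag{1.4}$$

If the conditions fail, then (1.1) shows that $\mathbb P[X_t(i)\ne X_t(j)]\to0$ and $\mathbb P[Y_t(i)=1]\to0$ from every initial state. The theorem therefore determines all invariant laws of both processes for every $\alpha<1$. Part (a) answers Question Q1 of [16], which was settled there for the rebellious model only.

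**Theorem 2** (The coexistence phase is open). *For each of the three models, the set of $\alpha$ for which $X$ coexists is open in $[0,1)$ and contains $0$.*

Thus $X$ dies out at any critical point below one. This agrees with simulations of the rebellious model [17, 18].

The next statement answers Question Q2 of [16]. For $d=1$, one says that $X$ has *interface tightness* if the state $1_{(-\infty,0]}$ is positively recurrent for $X$ modulo translations.

**Corollary 3** (Stability implies extinction). *If $Y$ is stable, or if $d=1$ and $X$ has interface tightness, then none of the conditions in Theorem 1(a) holds.*

Swart [17] proved noncoexistence for $\alpha>0$ under a stronger form of interface tightness, in which the equilibrium number of type changes has finite mean.

## 2. Methods and discussion

**2.1. Spreading.** We treat $X$ and $Y$ together. We call the configurations $\delta_i$ *sites*, and the configurations $\delta_i+\delta_j$ with $i,j$ nearest neighbors *bonds*. Distances are Euclidean, and $B(i,L)$ denotes a closed ball.

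**Definition 3** (Admissible systems). Let each of $\mathcal E$ and $\mathcal F$ be either the family of sites or the family of bonds. A cancellative system $Z$ is *admissible* if the following hold.

(A1) The rates have finite range and are invariant under all symmetries of $\mathbb Z^d$.

(A2) If $a(A)>0$, then the columns of $A$ lie in $\mathcal S:=\operatorname{span}\mathcal E$ and its rows lie in $\operatorname{span}\mathcal F$.

(A3) If $e\in\mathcal E$ and $f\in\mathcal F$ have disjoint supports, then $1+ef^{\mathrm T}$ is a product of maps $1+A$ with $a(A)>0$.

We say that $Z$ *survives* if, from some initial state in $\mathcal S$, it avoids $\underline0$ forever with positive probability. Put $\mathcal F_i:=\{f\in\mathcal F:f(i)=1\}$. A site $i$ is *active* in $z$ if $\langle f,z\rangle=1$ for some $f\in\mathcal F_i$. By (A2), the dynamics preserve $\mathcal S$, and configurations without active sites are traps.

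Lemma 17 shows that $X$ is admissible with $(\mathcal E,\mathcal F)=(\text{sites},\text{bonds})$, and that $Y$ is admissible with the roles exchanged. Survival then has the same meaning as in Definition 2. Most of the paper is spent on the following result.

**Theorem 4** (Spreading). *Let $Z$ be an admissible system that survives. For each $\eta>0$ there are $L<\infty$ and $\mu>0$ such that, for every initial state,*
$$\limsup_{t\to\infty,\ t\in\mathbb N}\ \sup_{|j|\le\mu t}\mathbb P\big[Z_t\text{ has an active site, but none in }B(j,L)\big]\le\eta.$$

**2.2. Ideas of the proof.** In a monotone system one can discard particles and restart from a fully occupied box. Our substitute is a *hidden subspace*: a space $H$ such that the conditional law of $Z_t$, given our observations, is invariant under adding elements of $H$. Such a space evolves independently of the rest of the configuration, and it forces $Z_t$ to be active on its support with high probability. We can repeatedly trade it for a fresh local space. We call such a trade a *hop*.

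The main step is to show that a surviving process is *wide*. On arbitrarily large scales, with probability bounded below by an absolute constant, its diameter becomes comparable to the distance it has travelled. If it were not wide, it would have to follow a symmetric random walk made of hops, and so it would move slowly. But two such walks inside the process separate on the same time scale, which is a contradiction.

When the process is wide, a hop can choose between two distant endpoints. This gives a drift in any prescribed direction, and a block construction follows from the law of large numbers.

**2.3. Related work and open problems.** The plan of deriving a block construction from survival, by restarting from seeds and steering them, is due to Bezuidenhout and Grimmett [2]. Bezuidenhout and Gray [1] extended it to attractive spin systems. That class contains the affine model and the Neuhauser–Pacala model with $\alpha\ge1/2$, so in these cases openness of the *survival* region goes back to [1]. These arguments use monotonicity and positive correlations; see [14, Section 8.2] for the obstacle that arises when the latter fail.

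Foxall [10] applied the construction to an additive system and to its dual, in order to prove that finite and infinite survival are equivalent. Our deduction of Theorem 1(a) follows that pattern. Another approach for additive systems is given in [5]. For nonmonotone systems on $\mathbb Z$, the shape theorem of [3] takes a comparison with oriented percolation as a hypothesis.

The last part of our proof, which passes from many close encounters of $X$ and $Y$ to complete convergence, follows [4, 12, 16]. The contour argument in Section 5.2 is the standard one [9].

We do not determine for which $\alpha$ coexistence holds, so Questions Q3 and Q4 of [16] remain open. For the Neuhauser–Pacala model with $d\ge2$, complete convergence is expected for all $\alpha<1$ (see [8]). Theorem 1 reduces this to proving survival.

**2.4. Outline.** Section 3 constructs hops, and Section 4 shows that surviving processes are wide. Theorem 4 is proved in Section 5. Theorems 1 and 2 and Corollary 3 are proved in Section 6.

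## 3. Hidden subspaces

**3.1. Generalities.** In Sections 3–5, $Z$ is an admissible system that survives. We use the graphical representation, in which each map $1+A$ is applied at the points of an independent Poisson process of rate $a(A)$. Such a point *involves* the sites that index a nonzero row or column of $A$, and it carries an arrow from $j$ to $i$ when $A(i,j)=1$.

This defines random linear maps $\Phi_{s,t}$ with $Z_t=\Phi_{s,t}Z_s$. Every site of $\operatorname{supp}\Phi_{s,t}z$ can be reached from $\operatorname{supp}z$ by a path that follows arrows forward in time. *Step $k$* is the time interval $(k-1,k]$, and $\Phi_k:=\Phi_{k-1,k}$. Until Section 6, times are integers.

By a *space* we mean a finite-dimensional subspace $H$ of $\mathcal S$. Its support is the union of the supports of its elements, and $\operatorname{diam}H$ is the diameter of this set.

If $v\ne\underline0$ is finite, then every extreme point of the convex hull of $\operatorname{supp}v$ is active in $v$. Hence:
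$$\text{if $i$ is an extreme point of the convex hull of $\operatorname{supp}H$, then some $f\in\mathcal F_i$ does not vanish on $H$.}\tag{3.1}$$
Here $f$ acts as the linear form $\langle f,\cdot\rangle$. Note that the diameter is attained at two extreme points.

**3.2. Gates.** For $n\ge3$, let $U_i$ be the span of all $e\in\mathcal E$ supported in $\{j:2\le\|j-i\|_\infty\le n\}$.

**Lemma 5** (Gates). *For each $n$ there are $K<\infty$, $p>0$ and cubes $\Lambda_i$ with $\operatorname{supp}U_i\subset\Lambda_i\subset B(i,K)$ such that the following holds. Let $\omega_k$ consist of the Poisson points of step $k$, together with suitable independent labels at the sites. Then $\omega_k$ determines a set $G_k\subset\mathbb Z^d$ of* gates, *each with a* sensor *$f_i\in\mathcal F_i$ and a* load *$u_i\in U_i$, with these properties.*

(a) *The cubes $\Lambda_i$, $i\in G_k$, are disjoint. Once the points inside them are deleted, no remaining point of step $k$ involves them. If $\Psi_k$ is the map defined by the remaining points, then*
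$$\Phi_kz=\Psi_kz+\sum_{i\in G_k}\langle f_i,z\rangle u_i.\tag{3.2}$$

(b) *Let $\xi_k$ consist of $G_k$, the sensors and the remaining points. Given $\xi_k$, the loads are independent and $u_i$ is uniform on $U_i$.*

(c) *Whether $i$ is a gate, and its sensor and load, depend only on $\omega_k$ in $B(i,K)$. For each $f\in\mathcal F_i$, the site $i$ is a gate with sensor $f$ with probability $p$. The construction commutes with the symmetries of $\mathbb Z^d$.*

*Proof.* Let $f\in\mathcal F_i$, and let $u=e_1+\dots+e_m$ be a sum of generators of $U_i$. Then $1+uf^{\mathrm T}=\prod_l(1+e_lf^{\mathrm T})$. By (A3), we can choose a cube $\Lambda_i$ centered at $i$ so large that all these maps are products of maps of positive rate that involve only sites of $\Lambda_i$.

Let $E_i(f,u)$ be the event that no point of step $k$ involves both $\Lambda_i$ and its complement, and that the points inside $\Lambda_i$ compose to $1+uf^{\mathrm T}$. Its probability $q(f,u)$ is positive. Let $q_*$ be the least of these probabilities.

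Give each site a uniform element $f_i$ of $\mathcal F_i$ and two uniform labels in $[0,1]$. Call $i$ a candidate if its first label is the largest in $B(i,K)$. Here $K$ is so large that every point involving $\Lambda_i$ lies in $B(i,K)$, and that no point can involve the cubes of two candidates. A candidate $i$ is a gate with load $u$ if $E_i(f_i,u)$ occurs and its second label is at most $q_*/q(f_i,u)$.

Given the candidates and the $f_i$, the points involving the cubes of different candidates are independent of each other and of all other points. Each load occurs with the same probability $q_*$. The assertions follow. $\square$

A gate $i\in G_k$ *fires* if $\langle f_i,Z_{k-1}\rangle=1$. We put
$$V_k:=\Phi_{0,k}U_0,\qquad d_n:=\lim_{k\to\infty}\dim V_k=\min_k\dim V_k.$$
The next lemma is the only place where we use survival directly.

**Lemma 6** (Many surviving directions). *As $n\to\infty$, $d_n\to\infty$ in probability.*

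*Proof.* Let $\mathcal D$ be the random subspace of those $v\in\mathcal S$ with $\Phi_{0,k}v=\underline0$ for some $k$. The dimension of $\mathcal S/\mathcal D$ is invariant under spatial translations of the Poisson points. By ergodicity it a.s. equals a constant $d_\infty\le\infty$.

The number $d_n$ is the dimension of the image of $U_0$ in $\mathcal S/\mathcal D$. The space $U_0$ contains all $e\in\mathcal E$ supported in $\{2,\dots,n\}^d$, and suitable translates of these cubes increase to $\mathbb Z^d$. Hence $d_n\to d_\infty$ in probability.

Suppose that $d_\infty<\infty$, and fix $n$ with $\mathbb P[d_n=d_\infty]\ge1/2$. Start from any nonzero $v\in\mathcal S$ and fix an active site $i$. With probability at least $p$, a gate at $i$ fires in step 1. On this event $Z_1=z+u_i$, where $z\in\mathcal S$, the uniform load $u_i$ and the later steps are independent.

With probability at least $1/2$, the space $U_i$ maps onto the quotient $\mathcal S/\mathcal D$ defined by the later steps. In that case $z+u_i$ lies in the corresponding $\mathcal D$ with probability $2^{-d_\infty}$. So the extinction probability is at least $p2^{-d_\infty-1}$ from every state in $\mathcal S$. By Lévy's zero–one law it equals one, which contradicts survival. $\square$

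**3.3. Explorations.** Let $\mathcal G$ be a $\sigma$-field and $H$ a $\mathcal G$-measurable space. We say that $H$ is *hidden* in $Z_k$, given $\mathcal G$, if the conditional law of $Z_k$ is invariant under $z\mapsto z+v$ for all $v\in H$.

Subspaces of a hidden space are hidden. The space $H$ also remains hidden if we add to $\mathcal G$ independent randomness, or a function of $Z_k$ that is constant on cosets of $H$.

By the observation preceding (3.1), each coset of $H$ contains at most one configuration with no active site in $\operatorname{supp}H$. It also contains at most one configuration that vanishes on $\operatorname{supp}H$. So if $H$ is hidden, then
$$\mathbb P[Z_k\text{ has no active site in }\operatorname{supp}H\mid\mathcal G]\le2^{-\dim H},\qquad\mathbb P[Z_k=0\text{ on }\operatorname{supp}H\mid\mathcal G]\le2^{-\dim H}.\tag{3.3}$$

We explore the process one step at a time. Let $\mathcal G$ be the information collected by time $k-1$, so that $(\mathcal G,Z_{k-1})$ is independent of $\omega_k$. We reveal $\xi_k$ and then choose, possibly at random, a set $Q\subset G_k$ of gates to *read*. For $i\in Q$ we reveal the *answer* $\langle f_i,Z_{k-1}\rangle$ but not the load. For the other gates we reveal the load but not the answer. Let $\mathcal G'$ be the resulting $\sigma$-field.

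**Lemma 7** (Reading gates). *Let $H$ be hidden in $Z_{k-1}$, given $\mathcal G$, and put $H^\circ:=\{v\in H:\langle f_i,v\rangle=0\ \forall i\in Q\}$.*

(a) *If $Q_1\subset Q$ is a finite $\mathcal G'$-measurable set of gates that fire, then $\Phi_kH^\circ+\sum_{i\in Q_1}U_i$ is hidden in $Z_k$, given $\mathcal G'$.*

(b) *Suppose that those sensors $f_i$, $i\in Q$, which do not vanish on $H$ are linearly independent on $H$. Then their answers are independent fair coins, conditionally on $\mathcal G$, $\omega_k$, $Q$ and the other answers.*

*Proof.* Under the conditioning in (b), the law of $Z_{k-1}$ is $H$-invariant. The sensors in question map $H$ onto the set of all possible answer vectors. This proves (b).

For (a), let $\Phi^Q_k$ be the map (3.2) with the terms $i\in Q$ omitted. It is $\mathcal G'$-measurable and agrees with $\Phi_k$ on $H^\circ$, and
$$Z_k=\Phi_k^QZ_{k-1}+\sum_{i\in Q,\ i\text{ fires}}u_i.$$
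Given $\mathcal G'$, the law of $Z_{k-1}$ is $H^\circ$-invariant. By Lemma 5(b), the loads $u_i$, $i\in Q$, are still uniform and independent of each other and of $Z_{k-1}$. The claim follows. $\square$

**3.4. Hops.** We fix the absolute constants
$$\lambda:=10^{10},\qquad\gamma:=\lambda^{-2}.$$
Given $0<\varepsilon\le\gamma/8$, we use Lemma 6 to choose first $r$, then $n$, and then $S$ such that
$$(3/4)^r+2\,\mathbb P[d_n<2r+2]+\mathbb P[\mathrm{Bin}(S,p^2)<r]\le\varepsilon/2.\tag{3.4}$$
The length scale $D$ is taken large after these choices. Put
$$\tau_D:=\inf\{k:\operatorname{supp}V_k\not\subset B(0,D)\},\qquad J:=D/\sqrt{\log D}.$$

Step $k$ is *calm near $g$* if no path that starts in $B(g,2D)$ and uses the points recorded in $\xi_k$ gets farther than $J/2$ from its starting site. For large $D$, this event depends only on $\omega_k$ in $B(g,3D)$. When it occurs and $\operatorname{supp}v\subset B(g,2D)$, the configuration $\Phi_kv$ is determined by $\omega_k$ in $B(g,3D)$, and it is supported within distance $J$ of $\operatorname{supp}v$.

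**Lemma 8** (Crude time bound). *There is a $C<\infty$ such that, with $t_D:=\lceil e^{CD}\rceil$, the following holds with probability tending to one as $D\to\infty$. The first $t_D+S$ steps are calm near $0$, and either $\tau_D\le t_D$ or $V_{t_D}=\{\underline0\}$.*

*Proof.* Suppose that $V_k\neq\{\underline0\}$. Apply (3.1) at an extreme point with maximal first coordinate. With probability at least $p':=p2^{-\dim U_0}$, the next step has a gate there whose sensor and load increase the maximal first coordinate of the support. So from any nonzero space, the support leaves $B(0,D)$ within $2D+1$ steps with probability at least $(p')^{2D+1}$. The second assertion follows for large $C$.

A path that travels a distance $J/2$ uses at least $m\ge cJ$ arrows, for some $c>0$. The expected number of paths with $m$ arrows from a given site in one step is at most $C_1^m/m!$, for some $C_1<\infty$. Since $J\log J/D\to\infty$, this is smaller than any exponential in $D$. A union bound gives the first assertion. $\square$

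**Definition 4** (Hop). Let $1\le T\le t_D$. A *hop* with parameters $(D,T)$ starts from one site $g_1$, or from two sites $g_1,g_2$ with $|g_1-g_2|\ge8D$. It starts at a time when the sum of the spaces $H^j:=U_{g_j}$ is hidden, and it has two phases.

*Flight.* In each step we read no gates and replace $H^j$ by $\Phi_kH^j$. The flight ends after $T$ steps, or earlier if some $\operatorname{supp}H^j$ leaves $B(g_j,D)$.

*Landing.* In each further step we check whether, for every $j$, there is a gate whose sensor does not vanish on $H^j$. If not, we replace $H^j$ by $\Phi_kH^j$. If so, we make an *attempt*: for each $j$ we choose such a gate $g_j'$ uniformly and read it. If all chosen gates fire, the hop *succeeds* and ends at the sites $g'_j$, with the new spaces $U_{g'_j}$. Otherwise we replace $H^j$ by $\Phi_k(H^j\cap\ker f_{g'_j})$.

The hop is stopped, and *fails*, at the first step that is not calm near some $g_j$. It also fails if a step that does not end the hop leaves some $H^j$ with dimension below $r$, or if $S$ landing steps pass without success. The *displacements* are $\Delta_j:=g'_j-g_j$ on success and $\Delta_j:=0$ on failure.

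**Lemma 9** (Properties of hops). *For large $D$, uniformly in $T\le t_D$, the following hold.*

(a) *As long as the hop has not failed, $\sum_jH^j$ is hidden, $\dim H^j\ge r$ and $\operatorname{supp}H^j\subset B(g_j,2D)$. The site $g'_j$ lies within distance $D/4$ of the support that $H^j$ had at the end of the flight, and $|\Delta_j|\le2D$.*

(b) *Given the information collected before it starts, the hop has the same law as if all answers were replaced by independent fair coins. With this replacement, it uses $\omega$ only in the balls $B(g_j,3D)$. Its law is invariant under the reflection $\Delta_j\mapsto-\Delta_j$, for each $j$ separately.*

(c) *The hop fails with probability at most $\varepsilon$.*

*Proof.* Take $D$ so large that $(S+2)J\le D/4$. Parts (a) and (b) follow by induction from Lemma 7 and calmness. When there are two spaces, their supports are far apart, so the two sensors read in an attempt are linearly independent on $H^1+H^2$. For the symmetry, reflect $\omega$ in $B(g_j,3D)$ through $g_j$.

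For (c), note that after $l$ unsuccessful attempts, $H^j$ has codimension at most $l$ in the image of $U_{g_j}$ under the flow. The probability that one of these images ever has dimension below $2r+2$ is at most $2\mathbb P[d_n<2r+2]$. By (3.1), each landing step contains an attempt with conditional probability at least $p^2$. In each attempt, all chosen gates fire with probability at least $1/4$. The claim now follows from (3.4) and Lemma 8. $\square$

This argument has two dimensions to spare, which we use in Section 5.

We compute probabilities for hops in the *coin model* of Lemma 9(b), which does not refer to $Z$. In that model, a sequence of hops can be continued after a failure by starting again from the same site.

## 4. Surviving processes are wide

A *fork* in step $k$ is a pair of gates $i,i'\in G_k$ with $|i-i'|\ge\gamma D$, neither of whose sensors vanishes on $V_{k-1}$. Let $\kappa_D$ be the first step $k\le\tau_D$ that contains a fork, with $\kappa_D:=\infty$ if there is none.

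**Proposition 10** (Forks). *There are arbitrarily large $D$ with $\mathbb P[\kappa_D<\infty]\ge\gamma$.*

It is essential that $\gamma$ does not depend on $\varepsilon$. We argue by contradiction, and assume for the rest of this section that
$$\mathbb P[\kappa_D<\infty]<\gamma\qquad\text{for all large }D.\tag{4.1}$$
Put
$$W_D:=\{\operatorname{diam}V_k\ge2\gamma D\text{ for some }k\le\tau_D\},\qquad T(D):=\min\{k:\mathbb P[\tau_D\le k]\ge1/2\}.$$
The function $T(D)$ is nondecreasing. By (3.4) and Lemma 8, $1\le T(D)\le t_D$ for large $D$. We need three lemmas, each valid under (4.1) for all large $D$.

**Lemma 11** (Thinness). $\mathbb P[W_D]\le2\gamma$.

**Lemma 12** (Thin processes are slow). *We have $\mathbb P[\tau_{\lambda D}\le\lambda^{3/2}T(D)]\le1/10$. In particular, $T(\lambda D)\ge\lambda^{3/2}T(D)$.*

**Lemma 13** (Slow processes split). *With probability at least $4/5$, there is a $k\le\lambda^3T(D)$ with $\operatorname{diam}V_k\ge2D$.*

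*Proof of Proposition 10.* By Lemma 12, with probability at least $9/10$,
$$\tau_{\lambda^2D}>\lambda^{3/2}T(\lambda D)\ge\lambda^3T(D).$$
Since $2\gamma\lambda^2D=2D$, Lemma 13 gives $\mathbb P[W_{\lambda^2D}]\ge7/10$. This contradicts Lemma 11. $\square$

*Proof of Lemma 11.* On the event of Lemma 8, $\operatorname{diam}V_k$ increases by at most $2J$ per step up to time $\tau_D$. If $W_D$ also occurs, then there are at least $\gamma D/(2J)-1$ times $k<\tau_D$ with $\operatorname{diam}V_k\ge\gamma D$. By (3.1) and Lemma 5(c), after each such time the next step contains a fork with conditional probability at least $p^2$. Hence
$$\mathbb P[W_D,\ \kappa_D=\infty]\le(1-p^2)^{\gamma D/(2J)-1}+o(1)\longrightarrow0,$$
and (4.1) gives the claim. $\square$

In the next two proofs, $Z_0$ is uniform on $U_0$. Then $Z_k\in V_k$ for all $k$, and $Z$ dies out with probability $\mathbb E[2^{-d_n}]\le\varepsilon$.

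*Proof of Lemma 12.* The space $U_0$ is hidden at time 0. Starting from the origin, we make $M:=4\lambda^{3/2}$ successive one-site hops with parameters $(D,T(D))$. We stop early if a hop fails or ends outside $B(0,\lambda D/8)$.

While this exploration runs, its hidden space $H_k$ has dimension at least $r$ and is supported in $B(0,\lambda D/4)$. We may therefore also reveal, at each time $k$, the restriction of $Z_k$ to the complement of $B(0,\lambda D/2)$. Let $\zeta$ be the first time at which this restriction is nonzero. Applying (3.3) on each event $\{\zeta=k\}$ gives
$$\mathbb P\big[\text{the exploration is running at time }\zeta,\text{ and }Z_\zeta=0\text{ on }B(0,\lambda D/4)\big]\le2^{-r}\le\varepsilon.\tag{4.2}$$

In the coin model, the displacements are i.i.d., symmetric and bounded by $2D$. Each hop independently lasts at least $T(D)$ steps with probability at least $1/2-\varepsilon\ge1/3$. By the inequalities of Kolmogorov and Chebyshev, the probability that the exploration has stopped by time $\lambda^{3/2}T(D)$ is at most
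$$M\varepsilon+\frac{M(2D)^2}{(\lambda D/8)^2}+\mathbb P[\mathrm{Bin}(M,\tfrac13)\le M/4]\le M\varepsilon+\frac{256M}{\lambda^2}+\frac{32}M\le\frac1{20}.$$

Now suppose that $\tau_{\lambda D}\le\lambda^{3/2}T(D)$, that $W_{\lambda D}$ does not occur, that $Z$ survives, and that the exploration has not stopped by time $\lambda^{3/2}T(D)$. Up to time $\tau_{\lambda D}$ we then have $\operatorname{diam}V_k<\lambda D/4$. So at time $\tau_{\lambda D}$ the support of $V$ is disjoint from $B(0,\lambda D/2)$, and therefore $\zeta\le\tau_{\lambda D}$. At time $\zeta$, the same bound on the diameter forces $Z_\zeta$ to vanish on $B(0,\lambda D/4)$. Thus the event in (4.2) occurs.

We conclude that
$$\mathbb P[\tau_{\lambda D}\le\lambda^{3/2}T(D)]\le2\gamma+\varepsilon+\tfrac1{20}+\varepsilon\le\tfrac1{10}.\qquad\square$$

*Proof of Lemma 13.* Fix $D_0\ge K$ such that Lemmas 9, 11 and 12, and the bounds $1\le T(D)\le t_D$, hold on all scales from $D_0$ on. Iterating Lemma 12 gives
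$$T(D')\le\lambda^{3/2}(D'/D)^{3/2}\,T(D)\qquad(D_0\le D'\le D).\tag{4.3}$$
In particular, $T(D)/D^{4/3}\to\infty$. We explore $Z$ by alternating two procedures.

*Waiting.* We take $H=\{\underline0\}$, observe $Z$, and read all gates. We do so until either $Z=\underline0$, or two gates at distance at least $8D_0$ fire in the same step. In the second case, Lemma 7 allows us to start a two-site hop from these gates.

The expected waiting time is bounded by a constant $C_0$ that depends neither on $D$ nor on the current finite state $z$. Indeed, if $\operatorname{supp}z$ has diameter at least $8D_0$, then the wait ends in the next step with probability at least $p^2$. Up to translation, there are only finitely many other nonzero $z$. By (A3), each of them can acquire a distant $e\in\mathcal E$, and hence such a diameter, in one step.

*Hopping.* From two sites $g_1,g_2$ at distance $w\in[8D_0,8D)$, we make a two-site hop with parameters $(D',T(D'))$, where $D':=w/8$. The vector $\Delta:=\Delta_2-\Delta_1$ is symmetric and $|\Delta|\le w/2$.

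With probability at least $1/2-\varepsilon-4\gamma\ge1/4$, the hop succeeds, its flight ends by an exit from a ball, and neither of the two translates of $W_{D'}$ occurs. On this event, the space $H^j$ that exits is supported outside $B(g_j,(1-2\gamma)D')$. Then $|\Delta_j|\ge D'/2$ by Lemma 9(a). The separate symmetries in Lemma 9(b) now give
$$\mathbb E|\Delta|^2=\mathbb E|\Delta_1|^2+\mathbb E|\Delta_2|^2\ge D'^2/16=w^2/1024.$$

The Hessian of $h\mapsto|h|^{4/3}$ is at least $\frac49|h|^{-2/3}$ times the identity. Hence, for $|h|=w$ and $|\Delta|\le w/2$,
$$\tfrac12\big(|h+\Delta|^{4/3}+|h-\Delta|^{4/3}\big)\ge w^{4/3}+\tfrac16w^{-2/3}|\Delta|^2.$$
Let $w'$ be the new distance on success, and put $w':=0$ on failure. It follows that
$$\mathbb E\big[(w')^{4/3}\big]\ge\big(1+\tfrac1{6144}-\varepsilon\big)w^{4/3}\ge(1+10^{-4})\,w^{4/3}.\tag{4.4}$$

*Cycles.* We begin with a wait and then run cycles. A cycle is a hop, followed by a wait if $w'<8D_0$. Let $w_l$ be the distance between the two sites after $l$ cycles, with $w_l:=12D$ if the last wait ended in extinction. We stop at the first index $\nu$ with $w_\nu\ge8D$.

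In every cycle $w_{l+1}\wedge12D\ge w'$. So (4.4) shows that, for $l<\nu$, the quantity $(w_l\wedge12D)^{4/3}$ has conditional drift at least $10^{-4}w_l^{4/3}$. Therefore
$$\mathbb E\sum_{l<\nu}w_l^{4/3}\le10^4(12D)^{4/3}.$$
By (4.3) and the fact that $T(D)/D^{4/3}\to\infty$, for large $D$ a cycle started at distance $w$ has expected duration at most
$$T(w/8)+S+C_0\le2\lambda^{3/2}\big(w/(8D)\big)^{4/3}\,T(D).$$
The whole exploration thus has expected duration at most
$$C_0+2\cdot10^4(3/2)^{4/3}\lambda^{3/2}T(D)\le10^5\lambda^{3/2}T(D)\le\tfrac1{10}\lambda^3T(D).$$

With probability at least $9/10-\varepsilon$, it therefore ends by time $\lambda^3T(D)$ without extinction. In that case two gates at distance at least $8D$ fire in some step $k$, so that $\operatorname{diam}V_{k-1}\ge8D-2$. $\square$

## 5. Comparison with oriented percolation

**5.1. Steering.** Let $D$ be a large scale supplied by Proposition 10, and put
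$$T:=\min\{k:\mathbb P[\kappa_D\le k]\ge\gamma/2\}.$$
Then also $\mathbb P[T\le\kappa_D<\infty]\ge\gamma/2$. For large $D$, Lemma 8 gives $T\le t_D$. Moreover $T\ge S$, because $\mathbb P[\kappa_D\le S]\to0$.

Let $\theta\in\mathbb R^d$ be a unit vector. A *steered hop* in direction $\theta$ is a one-site hop with parameters $(D,T)$, with one modification. We describe it for a hop that starts from the origin at time 0.

If $\kappa_D\le T$, then step $k=\kappa_D$ is the last step of the flight. In this step we choose an ordered fork $(i,i')$ uniformly, and read whichever of its two gates lies farther in direction $\theta$. If that gate fires, the hop ends there. Otherwise the landing begins with the space
$$\Phi_k(V_{k-1}\cap\ker f_i\cap\ker f_{i'}).\tag{5.1}$$
The rules for failure are unchanged.

At most two extra dimensions are lost in (5.1). So Lemma 9 remains valid, apart from the symmetry of the displacement and the statement about the distance from $g'_j$ to the support.

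**Lemma 14** (Drift). *A steered hop lasts at most $2T$ steps, and it lasts at least $T$ steps with probability at least $\gamma/4$. Its displacement satisfies $\mathbb E[\theta\cdot\Delta]\ge\beta D$, where $\beta:=\gamma^2/(16d)$.*

*Proof.* The duration is at most $T+S\le2T$. It is at least $T$ if the hop succeeds and $T\le\kappa_D<\infty$.

Let $F$ be the event that $\kappa_D\le T$, that the hop has not failed before step $\kappa_D$, and that this step is calm. Then $\mathbb P[F]\ge\gamma/2-\varepsilon\ge\gamma/4$.

Compare the steered hop with the variant that always reads $i$. That variant is symmetric, so its mean displacement is zero. In both versions the gate that is read fires with probability $1/2$. If it does not fire, both versions continue from the same space (5.1). Hence
$$\mathbb E[\theta\cdot\Delta]=\tfrac12\,\mathbb E\big[(\theta\cdot(i'-i))^+;F\big]=\tfrac14\,\mathbb E\big[|\theta\cdot(i'-i)|;F\big].$$
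On $F$, the law of $h:=i'-i$ is invariant under permutations and sign changes of the coordinates. Therefore
$$\mathbb E\big[|\theta\cdot h|;F\big]\ge\mathbb E\big[(\theta\cdot h)^2/|h|;F\big]=\frac1d\,\mathbb E\big[|h|;F\big]\ge\frac{\gamma^2D}{4d}.\qquad\square$$

A *walker* with target $c\in\mathbb R^d$ makes successive steered hops, each in the direction from its current site to $c$ (any direction if these coincide). Given $L$ and $T_*$, and counting time from its start, we say that the walker *arrives* if:

(i) every hop begun before time $3T_*$ begins in $B(c,4L)$ and succeeds;

(ii) each of these hops that ends at time $T_*/2$ or later ends in $B(c,L)$.

We stop the walker after these hops, or as soon as (i) is violated. If $L\ge3D$, it uses $\omega$ only in $B(c,5L)$.

**Lemma 15** (Finite-size criterion). *For each $\delta>0$, one can choose $\varepsilon\le\delta$, parameters $r,n,S,D,T$ as above, $L\ge3D$ and an integer $T_*\ge4T$ with the following property. Every walker that starts within distance $3L$ of its target arrives with probability at least $1-\delta$.*

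*Proof.* For a large integer $N$, put
$$b:=\lceil24/\beta\rceil,\qquad L:=ND,\qquad T_*:=bNT,\qquad M:=\lceil24bN/\gamma\rceil.$$
Consider the first $M$ hops in the coin model. By Lemma 14, the probability that their total duration is below $3T_*$ is at most $\mathbb P[\mathrm{Bin}(M,\gamma/4)<M\gamma/8]$.

Let $\ell_l$ be the distance to the target after $l$ hops. For any vector $h\ne0$,
$$|h-\Delta|\le|h|-\frac{h\cdot\Delta}{|h|}+\frac{|\Delta|^2}{2|h|}.$$
Together with Lemma 14, this shows that $\ell_l$ has conditional drift at most $-\beta D/2$ whenever $\ell_l\ge4D/\beta$.

The increments of $\ell_l$ are bounded by $2D$. So its martingale part stays within $L/4$ of zero for all $l\le M$, except on an event of probability at most $64M/N^2$. Off that event, consider the last index before $l$, if there is one, at which the distance was below $4D/\beta$. This gives
$$\ell_l\le\max\big\{3L-l\beta D/2+L/4,\ \ 4D/\beta+2D+L/2\big\}\qquad(l\le M).$$
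For large $N$, the right-hand side is always at most $4L$, and it is at most $L$ when $l\ge6N/\beta$. A hop that ends at time $T_*/2$ or later has index at least $T_*/(4T)\ge6N/\beta$.

The two error bounds depend only on $N$ and $d$, and they tend to zero as $N\to\infty$. Choose $N$ so that their sum is at most $\delta/2$. Then take $\varepsilon\le\min\{\gamma/8,\delta/(2M)\}$, so that all $M$ hops succeed with probability at least $1-\delta/2$. Finally choose $r,n,S,D,T$ for this $\varepsilon$. $\square$

**5.2. The block construction.** For small $\delta>0$, put
$$\pi(\delta):=2\delta+\sum_{m\ge1}2m\,3^m(2\delta)^{m/64}.$$
Then $\pi(\delta)\to0$ as $\delta\to0$.

**Proposition 16** (Spreading from a hidden space). *Assume the arrival estimate of Lemma 15, and that $2^{-r}\le\delta$. Let the law of $Z_0$ be invariant under adding elements of $U_g$. For $t\ge2T_*+2T$, let $k_t$ be the largest even integer with $k_tT_*+2T\le t$. Then*
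$$\mathbb P[Z_t\text{ has no active site in }B(j,5L)]\le\pi(\delta)\qquad(|j-g|\le k_tL).$$

*Proof.* For integers $|l|\le k$ with $l+k$ even, define block centers and time windows by
$$c(l,k):=g+\frac k{k_t}(j-g)+(lL,0,\dots,0),\qquad I_k:=\{kT_*+1,\dots,kT_*+2T\}.$$
We call $(0,0)$ *good*. For $k\ge1$, we call $(l,k)$ good if a gate in $B(c(l,k),L)$ fires in some step of $I_k$. The *children* of $(l,k)$ are $(l\pm1,k+1)$. A block is *closed* if it is good and one of its children is not.

*Step 1: closed blocks on one level.* Take $m$ blocks on a level $k\ge1$ whose first coordinates differ by at least 16, and specify one child of each. Condition on the entire past up to time $kT_*$, and start a new exploration with $H=\{\underline0\}$.

For each block, we read all gates in $B(c(l,k),L)$ during $I_k$ until one fires. From that gate we start a walker whose target is the center of the specified child. The target is within distance $3L$. If the walker arrives, then one of its hops ends during $I_{k+1}$ within distance $L$ of the target, so the child is good.

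The activities belonging to different blocks take place in the disjoint balls $B(c(l,k),7L)$. By Lemma 7, the sum of the walkers' spaces remains hidden. In each step, the walkers use independent parts of $\omega$ and receive independent fair answers.

Associate a process with each block, as follows. It equals $\delta$ until the block's walker starts. From then on, it equals the conditional probability, given the walker's own history, that the walker does not arrive. At the start of the walker this value is at most $\delta$. Afterwards the process is a martingale, and in each step the increments for different walkers are conditionally independent. The product of the $m$ processes is therefore a supermartingale.

Consequently, the probability that all $m$ walkers start and none arrives is at most $\delta^m$. Summing over the choices of children, we find that all $m$ blocks are closed with conditional probability at most $(2\delta)^m$. The same bound holds for $(0,0)$, with a walker started from $g$ at time 0.

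*Step 2: closed blocks on several levels.* Whether a block on level $k$ is closed is decided by time $(k+2)T_*$. Any set of $m$ blocks contains at least $m/16$ whose first coordinates agree modulo 16. The levels of these blocks have the same parity. Applying Step 1 level by level, we get
$$\mathbb P[m\text{ given blocks are all closed}]\le(2\delta)^{m/16}.\tag{5.2}$$

*Step 3: contours.* Use the coordinates $(a_1,a_2)=((k+l)/2,(k-l)/2)$. In these coordinates, the children of a block are its eastern and northern neighbors. Consider the square $\{0,\dots,k_t/2\}^2$, whose upper right corner is the block $(0,k_t)$.

Suppose that this corner is not good. Let $\mathcal C$ be the nearest-neighbor component of the origin among the good blocks of the square. Let $\mathcal C'$ be the component of the corner in the complement of $\mathcal C$. The edges between $\mathcal C$ and $\mathcal C'$ form a minimal cutset. They are therefore crossed by a self-avoiding dual path that enters through the left or top side, leaves through the bottom or right side, and has $\mathcal C$ on its right.

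Along this path, $a_1-a_2$ goes from a negative to a positive value. So if the path has $m$ steps, it has at most $2m$ possible starting points, and at least $m/2$ of its steps go east or south. Each such step passes between a good block and a child that is not good. A block accounts for at most two such steps, so the path determines at least $m/4$ closed blocks. By (5.2),
$$\mathbb P[(0,k_t)\text{ is not good}]\le\sum_{m\ge1}2m\,3^m(2\delta)^{m/64}.$$

*Step 4: the final time.* As in Step 1, start a walker from the block $(0,k_t)$ if this block is good, now with target $j=c(0,k_t)$. Time $t$ comes less than $3T_*$ steps after its start. Except on an event of probability at most $\delta$, the walker then holds a hidden space of dimension at least $r$ supported in $B(j,5L)$. An application of (3.3) completes the proof. $\square$

*Proof of Theorem 4.* Choose $\delta$ with $\pi(\delta)\le\eta$, and take the parameters of Lemma 15. Read all gates until the first step $s$ in which one fires. Let $g$ be a gate nearest to the origin among those that fire in this step.

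Configurations without active sites are traps. Hence the probability that $s>t$ and $Z_t$ has an active site is at most $(1-p)^t$. On $\{s<\infty\}$, the space $U_g$ is hidden in $Z_s$, so Proposition 16 applies from time $s$ onward.

Let $\mu<L/T_*$. For fixed $s$ and $g$ and all large $t$, the bound $|j|\le\mu t$ implies $|j-g|\le k_{t-s}L$. The probability that $s<\infty$ and $s+|g|>m$ tends to zero as $m\to\infty$. The theorem follows, with $5L$ in place of $L$. $\square$

## 6. Complete convergence

We return to the three voter models. Two more lemmas are needed.

**Lemma 17** (Admissibility). *For $\alpha<1$, the process $X$ is admissible with $(\mathcal E,\mathcal F)=(\text{sites},\text{bonds})$, and $Y$ is admissible with $(\mathcal E,\mathcal F)=(\text{bonds},\text{sites})$.*

*Proof.* Conditions (A1) and (A2) are clear from Section 1.2. By transposition, it suffices to check (A3) for $X$.

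Fix a bond $f$. Call a site $i\notin\operatorname{supp}f$ *reachable* if $1+\delta_if^{\mathrm T}$ is a product of maps of positive rate. Suppose that $i'$ is reachable, that $i\notin\operatorname{supp}f$, and that $A:=\delta_ih^{\mathrm T}$ has positive rate for some $h$ with $h(i)=0$ and $h(i')=1$. Put $A':=\delta_{i'}f^{\mathrm T}$. Then $A^2=A'^2=A'A=0$, and therefore
$$\big((1+A)(1+A')\big)^2=1+AA'=1+\delta_if^{\mathrm T}.$$
So $i$ is reachable.

If $d=1$, then the matrices $\delta_i(\delta_{i\pm1}+\delta_{i\pm2})^{\mathrm T}$ have positive rate in all three models. The two sites next to the bond are thus reachable, and induction outward gives all the others.

If $d\ge2$, then $\delta_i(\delta_j+\delta_k)^{\mathrm T}$ has positive rate for all distinct $j,k\in\mathcal N_i$. Some site $i$ satisfies $\operatorname{supp}f\subset\mathcal N_i$ and is therefore reachable. Reachability passes between nearest neighbors in the connected set $\mathbb Z^d\setminus\operatorname{supp}f$. $\square$

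The next lemma is a variant of [16, Lemma 7].

**Lemma 18** (Parity). *For each $L$ there are $K'<\infty$ and $q>0$ with the following property. Let $x$ or $y$ be finite. Let $i_1,\dots,i_N$ be sites at mutual distances at least $K'$ with $y(i_l)=1$. Suppose that for each $l$ there is a bond $f_l$, supported in $B(i_l,L)\setminus\{i_l\}$, with $\langle f_l,x\rangle=1$. Then*
$$\big|\mathbb E\big[(-1)^{\langle y,X^x_s\rangle}\big]\big|\le(1-2q)^N\qquad(1\le s\le2).$$

*Proof.* By Lemma 17, $1+\delta_{i_l}f_l^{\mathrm T}$ is the product of a sequence of maps of positive rate inside a cube around $i_l$. The size of this cube depends only on $L$. Take $K'$ so large that no Poisson point can involve two of the cubes.

For each $l$, consider two events concerning the time interval $(0,s]$. The first is that no point involves the $l$th cube. The second is that the points involving it form exactly the chosen sequence. Both events have probability at least some $q=q(L)>0$. Using independent labels, we thin both to have probability exactly $q$.

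With probability $1-(1-2q)^N$, one of the thinned events occurs for some $l$. Condition on the least such $l$ and on all points that do not involve its cube. The two events are then equally likely. The resulting values of $\langle y,X^x_s\rangle$ differ by $y(i_l)\langle f_l,x\rangle=1$, so the conditional expectation vanishes. $\square$

*Proof of Theorem 1.* Suppose that $X$ survives, and start it from product measure with intensity $1/2$. Up to any finite time, infinitely many initially discordant bonds remain untouched. So $X_t$ a.s. has active sites. By Theorem 4 and Fatou's lemma, for each $\eta>0$ there is an $L$ such that
$$\nu_X^{1/2}\big(\{x:x\text{ has no active site in }B(0,L)\}\big)\le\eta.$$
Hence $\nu_X^{1/2}(\{\underline0,\underline1\})=0$. In the same way, survival of $Y$ implies $\nu_Y^{1/2}(\{\underline0\})=0$. Together with (1.3), this proves (a) and the first assertion of (b).

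Now suppose that both processes survive, and let $x$ or $y$ be finite. Write $t=k+s+k'$, where $k=\lfloor t/2\rfloor$, $k'$ is an integer and $1\le s<2$. Take $X^x$ and $Y^y$ independent. By (1.1) and the Markov property, both sides of (1.1) equal
$$\mathbb E\big[\psi_s(X^x_k,Y^y_{k'})\big],\qquad\text{where }\psi_s(x',y'):=\mathbb E\big[(-1)^{\langle y',X_s^{x'}\rangle}\big].$$
Let $E_t$ be the event that $X^x_k\notin\{\underline0,\underline1\}$ and $Y^y_{k'}\neq\underline0$. We claim that
$$\mathbb E\big[\psi_s(X^x_k,Y^y_{k'});E_t\big]\longrightarrow0\qquad(t\to\infty).\tag{6.1}$$

Fix $\eta>0$, and take an integer $L$ for which Theorem 4 holds for both processes. Take $K'$ and $q$ from Lemma 18, with $4L+3$ in place of $L$. Choose $3N$ sites $j_l$ at mutual distances at least $K'+2L$, and put $j'_l:=j_l+(2L+2,0,\dots,0)$.

By Theorem 4 and Markov's inequality, the following holds on $E_t$, outside an event of probability at most $6\eta+o(1)$. The configuration $X^x_k$ has an active site in $B(j_l,L)$ for at least $2N$ indices $l$, and $Y^y_{k'}$ has a particle in $B(j'_l,L)$ for at least $2N$ indices $l$. At least $N$ indices then have both properties, and Lemma 18 applies.

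The absolute value of the expression in (6.1) thus has limit superior at most $6\eta+(1-2q)^N$. Letting $N\to\infty$ and then $\eta\to0$ proves (6.1).

It remains to consider the complement of $E_t$. If $X^x_k=\underline0$ or $Y^y_{k'}=\underline0$, then $\psi_s=1$. If $X^x_k=\underline1$, then $x$ is infinite, so $y$ is finite, and $\psi_s=(-1)^{|y|}$ by parity preservation. For finite $y$ and arbitrary $x$, we obtain
$$\lim_{t\to\infty}\mathbb E\big[(-1)^{\langle y,X^x_t\rangle}\big]=\rho_0(x)+(-1)^{|y|}\rho_1(x)+\big(1-\rho_0(x)-\rho_1(x)\big)\rho(y).$$
For finite $x$ and arbitrary $y$, we obtain
$$\lim_{t\to\infty}\mathbb E\big[(-1)^{\langle Y^y_t,x\rangle}\big]=\rho(y)+\big(1-\rho(y)\big)\rho_0(x).$$
These parity functions span the local functions, so (1.2) yields (1.4). $\square$

*Proof of Theorem 2.* Let $\alpha=0$. In the Neuhauser–Pacala and rebellious models, every map of positive rate is then invertible, so $X$ survives. The affine model is then the threshold voter model, which coexists for $(d,R)\ne(1,1)$ by [6, 13].

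By Theorem 1(a), it remains to show that survival of $X$ is an open condition. Suppose that $X$ survives at $\alpha_0$. Choose $\delta$ with $\pi(2\delta)<1$, and fix the parameters of Lemma 15 at $\alpha_0$.

For $\alpha$ near $\alpha_0$, we construct gates with the same cubes and the same $K$. This is possible because positive rates remain positive and the range is bounded uniformly in $\alpha$. The probabilities $q(f,u)$ are continuous in $\alpha$.

In the coin model, a walker uses a space-time region of bounded size. In such a region, the Poisson points and gates for $\alpha$ and $\alpha_0$ can be coupled to agree with probability tending to one as $\alpha\to\alpha_0$. So for $\alpha$ near $\alpha_0$, the arrival estimate holds with $2\delta$ in place of $\delta$.

The proof of Proposition 16 uses survival only through this estimate. Hence, at parameter $\alpha$ and with $X_0$ uniform on $U_0$, we have $\mathbb P[X_t\neq\underline0]\ge1-\pi(2\delta)>0$ for all large integers $t$. Thus $X$ survives. $\square$

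*Proof of Corollary 3.* Suppose that the conditions of Theorem 1(a) hold. The process $Y^{\delta_0}$ never hits $\underline0$, so its law converges to $\nu_Y^{1/2}$. This limit is translation invariant and gives no mass to $\underline0$, so it is concentrated on infinite configurations. Hence $|Y^{\delta_0}_t|\to\infty$ in probability, and $Y$ is not stable.

Similarly, if $d=1$, then $X$ started from $1_{(-\infty,0]}$ never becomes constant, and its law converges to $\nu_X^{1/2}$. The number of discordant bonds therefore tends to infinity in probability. This rules out interface tightness. $\square$

## References

[1] Bezuidenhout, C. and Gray, L. (1994). Critical attractive spin systems. *Ann. Probab.* **22** 1160–1194.

[2] Bezuidenhout, C. and Grimmett, G. (1990). The critical contact process dies out. *Ann. Probab.* **18** 1462–1482.

[3] Birkner, M., Callegaro, A. and Černý, J. (2026). Linear spreading speed in non-monotone population models. arXiv:2607.08914.

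[4] Bramson, M., Ding, W. and Durrett, R. (1991). Annihilating branching processes. *Stochastic Process. Appl.* **37** 1–17.

[5] Campailla, C. and Swart, J. M. (2026). Equivalence of finite and infinite survival and sharpness of the phase transition for additive particle systems. arXiv:2611.11441.

[6] Cox, J. T. and Durrett, R. (1991). Nonlinear voter models. In *Random Walks, Brownian Motion, and Interacting Particle Systems* 189–201. Birkhäuser, Boston.

[7] Cox, J. T. and Perkins, E. A. (2014). A complete convergence theorem for voter model perturbations. *Ann. Appl. Probab.* **24** 150–197.

[8] Cox, J. T. and Perkins, E. A. (2023). A complete convergence theorem for the $q$-voter model and other voter model perturbations in two dimensions. arXiv:2310.00812.

[9] Durrett, R. (1984). Oriented percolation in two dimensions. *Ann. Probab.* **12** 999–1040.

[10] Foxall, E. (2015). New results for the two-stage contact process. *J. Appl. Probab.* **52** 258–268.

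[11] Griffeath, D. (1979). *Additive and Cancellative Interacting Particle Systems.* Lecture Notes in Math. **724**. Springer, Berlin.

[12] Handjani, S. (1999). The complete convergence theorem for coexistent threshold voter models. *Ann. Probab.* **27** 226–245.

[13] Liggett, T. M. (1994). Coexistence in threshold voter models. *Ann. Probab.* **22** 764–802.

[14] Marchand, R., Marcovici, I. and Siest, P. (2025). Richardson's model and the contact process with stirring: long time behavior. arXiv:2504.03627.

[15] Neuhauser, C. and Pacala, S. W. (1999). An explicitly spatial version of the Lotka–Volterra model with interspecific competition. *Ann. Appl. Probab.* **9** 1226–1259.

[16] Sturm, A. and Swart, J. (2008). Voter models with heterozygosity selection. *Ann. Appl. Probab.* **18** 59–99.

[17] Swart, J. M. (2013). Noninvadability implies noncoexistence for a class of cancellative systems. *Electron. Commun. Probab.* **18** no. 38, 1–12.

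[18] Swart, J. M. and Vrbenský, K. (2010). Numerical analysis of the rebellious voter model. *J. Stat. Phys.* **140** 873–899.
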